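\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title[Non-equilibrium dynamics of the Lennard-Jones gas]{Non-equilibrium
dynamics of the infinite Lennard-Jones gas in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Newton's equations are studied for an infinite system of particles in
$\R^d$, $d\geq 3$, whose pair potential has a singular repulsive core and
an integrable tail of arbitrary sign. The Lennard-Jones potential in
$\R^3$ is included. We prove that these equations have a unique tempered
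solution for all times, almost surely in local equilibrium states whose
profiles of temperature, activity and mean velocity are bounded and become
flat at infinity, however slowly. The profiles need not be close to
constants, and the density need not be small. For an arbitrary initial
state satisfying a Ruelle-type bound, the same is proved on a bounded time
interval.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of non-equilibrium statistical mechanics is to construct the
time evolution of infinitely many interacting particles, see
\cite{BCM,Lan75}. In a finite system, conservation of energy bounds the
velocities and keeps the particles apart. At positive density the total
energy is infinite, and only a local version of this argument is left. If
the speeds do not exceed $V$, then in unit time a particle can draw energy
from a ball of radius about $V$. This ball contains energy of order $V^d$,
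which leads to $V^2\lesssim V^d$. For $d\leq 2$ such an estimate can be
turned into a proof \cite{FD}. For $d\geq 3$ it gives nothing, and one has
to exclude by other means that energy collected from ever larger regions
concentrates in finite time. In three dimensions this has been achieved in
equilibrium \cite{Lan75,MPP,PPT} and for bounded potentials \cite{CMP,CMS}.
For singular potentials out of equilibrium, well-posedness has remained
open since the work of Fritz and Dobrushin \cite{FD}.

Our phase space $\Gamma$ consists of the countable sets
$\gamma=\{(q_i,p_i)\}\subset\R^d\times\R^d$ in which the positions $q_i$
are distinct and locally finite. An event is \emph{local} if it depends
only on the particles in a bounded region. A \emph{state} is a probability
measure $\mu$ on the $\sigma$-field generated by the local events, and
$\mu(F)$ denotes the integral of $F$. The evolution
$X(t)=\{(x_i(t),v_i(t))\}$ is to be found from
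\begin{equation}\label{N}
\dot x_i=v_i,\qquad \dot v_i=-\sum_{j\neq i}\nabla U(x_i-x_j),\qquad
X(0)=\gamma .
\end{equation}
Throughout, the potential is subject to the following conditions.

\begin{assumption}\label{Ass}
We have $d\geq3$ and $U=\phi+\psi$, where $\phi\in C^2(\R^d\setminus\{0\})$
and $\psi\in C^2(\R^d)$ are even. The core $\phi$ is nonnegative and
vanishes for $|x|\geq1$. There are $s\geq 2d$, $\kappa\in(0,1]$,
$c_0\in(0,1]$ and $C$ such that, with $\sigma=d+\kappa$ and $k=0,1,2$,
\[
1+\phi(x)\geq c_0|x|^{-s},\qquad |\nabla^k\phi(x)|\leq C|x|^{-s-k},\qquad
|\nabla^k\psi(x)|\leq C(1+|x|)^{-\sigma}.
\]
\end{assumption}

The potential $|x|^{-12}-|x|^{-6}$ in $\R^3$ satisfies this with $s=12$ and
$\kappa=1$. To each particle of a configuration $X$, and to each cell
$Q_z=z+[-1/2,1/2)^d$, $z\in\Z^d$, we assign the \emph{energies}
\begin{equation}\label{h}
h_i(X)=1+\frac12|v_i|^2+\frac12\sum_{j\neq i}\phi(x_i-x_j),\qquad
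H_z(X)=\sum_{x_i\in Q_z}h_i(X).
\end{equation}
Deleting particles does not increase the energies of the remaining ones.

One of our estimates adapts an inequality used in population dynamics. In their study of
the Bolker-Pacala model, Kondratiev and Kozitsky \cite{KK} dominate a
long-range dispersal kernel $a^+$ by a short-range competition kernel
$a^-$, at a cost linear in the size of the finite configuration $\xi$:
\begin{equation}\label{KK}
\theta\sum_{x\neq y\in\xi}a^+(x-y)\leq b|\xi|+\sum_{x\neq y\in\xi}a^-(x-y).
\end{equation}
From this they deduce that deaths by competition keep the states
sub-Poissonian, a property they call self-regulation. Here the core $\phi$
takes the place of $a^-$, and the tail $\psi$ that of $a^+$. We also use a
cutoff in \eqref{N} which resembles these deaths: a particle is removed when its
energy reaches a level $E$. We then show that a sub-Poissonian bound for
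the field of removals passes from level $E$ to a much higher level, and
improves in doing so. The question is whether the level can be sent to
infinity in this way, for all times and out of equilibrium.
Theorem~\ref{T1} shows that it can.

\section{The Results}

We call a state $\mu$ \emph{admissible} if there are $\lambda,M>0$ such
that
\begin{equation}\label{R}
\mu\Big(\exp\Big[\lambda\sum_{z\in A}H_z\Big]\Big)\leq e^{M|A|}
\quad\text{for all finite } A\subset\Z^d .
\end{equation}
This is a form of Ruelle's superstability estimate \cite{Ru}. Writing
$W=\int_0^1\one_{\{W>t\}}dt$ and using H\"older's inequality, one gets from
it
\begin{equation}\label{RW}
\mu\Big(\exp\Big[\lambda\sum_zW_zH_z\Big]\Big)\leq
\exp\Big[M\sum_zW_z\Big],\qquad 0\leq W\leq1 .
\end{equation}

A \emph{profile} is a bounded measurable map
$g=(\beta,\nu,u):\R^d\to\R\times\R\times\R^d$ with $\inf\beta>0$. Its
components are the inverse temperature, the logarithm of the activity and
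the mean velocity. By its \emph{bounds} we mean $\sup|g|$ and $\inf\beta$.
For finite $\gamma$, set
\begin{equation}\label{G}
G(\gamma)=\sum_i\Big\{\frac{\beta(q_i)}2\Big[|p_i-u(q_i)|^2+
\sum_{j\neq i}U(q_i-q_j)\Big]-\nu(q_i)\Big\}.
\end{equation}
Let $\mu_N$ be the state in $\bigcup_{|z|\leq N}Q_z$ whose density is
proportional to $e^{-G}$ with respect to the Lebesgue-Poisson measure
$\sum_n (n!)^{-1}dq_1dp_1\cdots dq_ndp_n$. A \emph{local equilibrium state}
with profile $g$ is a limit, on all local events, of a subsequence of
$(\mu_N)$. We check in Section~\ref{SG} that such states exist for every
profile and are admissible. Put
\[
{\rm osc}(g)=\limsup_{|x|\to\infty}\ \sup_{|y-x|\leq1}|g(y)-g(x)| .
\]

A solution of \eqref{N} on a bounded time interval is \emph{tempered} if
\begin{equation}\label{temp}
\sup_t\,\sup_i\ \frac{h_i(X(t))}{\log^{6/5}(2+|q_i|)}<\infty .
\end{equation}
Under this condition the configurations stay locally finite, and the series
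in \eqref{N} converge absolutely and uniformly in $t$.

\begin{theorem}\label{T1}
Let Assumption~\ref{Ass} hold. For every $\gamma\in\Gamma$ and $T>0$, the
problem \eqref{N} has at most one tempered solution on $[-T,T]$. If $\mu$
is a local equilibrium state with ${\rm osc}(g)=0$, then for $\mu$-almost
all $\gamma$ it has a solution on the whole of $\R$ which is tempered on
every bounded interval.
\end{theorem}

\begin{theorem}\label{T2}
Let Assumption~\ref{Ass} hold, and consider either of the following cases.
\begin{itemize}
\item[(i)] The state $\mu$ is admissible and $T\leq T_0$, where $T_0>0$
depends only on $U$, $\lambda$, $M$.
\item[(ii)] The time $T$ is arbitrary and $\mu$ is a local equilibrium
state with ${\rm osc}(g)<\epsilon_T$, where $\epsilon_T>0$ depends only on
$U$, $T$ and the bounds of $g$.
\end{itemize}
Then \eqref{N} has a tempered solution on $[-T,T]$ for $\mu$-almost all
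$\gamma$. Moreover, there are $C,c>0$ such that, for all $z\in\Z^d$ and
$E\geq1$,
\begin{equation}\label{tail}
\mu\Big(\sup_{|t|\leq T}\ \max_{q_i\in Q_z}h_i(X(t))>E\Big)\leq
C\exp(-cE^{0.9}).
\end{equation}
\end{theorem}

The proofs rest on two lemmas. The first is the version of \eqref{KK} that
we need. It bounds the power of the long-range forces by the energies
\eqref{h}. Let $n_z$ be the number of particles in $Q_z$, and set
$w_{z,L}(x)=(1+|x-z|/L)^{-\sigma}$.

\begin{lemma}\label{Ldom}
There is $C$ such that every finite configuration satisfies
$n_y^3\leq CH_y$ for all $y\in\Z^d$, and
\begin{equation}\label{dom}
\sum_iw(x_i)(1+|v_i|)\sum_{j\neq i}(1+|x_i-x_j|)^{-\sigma}\leq
C\sum_iw(x_i)h_i
\end{equation}
for $w\equiv1$ and for all $w=w_{z,L}$ with $L\geq1$.
\end{lemma}

To state the second lemma, we define the \emph{dynamics with removals}
$X^{E,n}$. It starts with those particles of $\gamma$ for which
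$|q_i|\leq n$ and $h_i(\gamma)<E$. They move by Newton's equations. Whenever
some of them reach the energy $E$, these are removed and the others go on.
There are finitely many removals and no collisions, so $X^{E,n}(t)$ is
defined for all $t\geq0$ and is measurable in $\gamma$. Given $T$, let
$\B_E$ be the random set of those $z\in\Z^d$ for which some particle with
$q_i\in Q_z$ is absent from $X^{E,n}(T)$ for infinitely many integers $n$.
Put $R(E)=\lceil\exp(E^{0.75})\rceil$. We say that the level $E$ is
\emph{sub-Poissonian with constant} $D\geq1$ if
\begin{equation}\label{P}
\mu(A\subset\B_E)\leq D\exp(-E^{0.9}|A|)
\end{equation}
for every finite set $A$ contained in a coset of $R(E)\Z^d$.

\begin{lemma}\label{Lstep}
Let $\mu$ be admissible. There is $E_*$, depending only on $U$, $\lambda$,
$M$ and an upper bound for $T$, with the following property. If a level
$E\geq E_*$ is sub-Poissonian with constant $D$, then so is the level
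$\exp(E^{0.8})$, with the same $D$.
\end{lemma}

\section{Comments and comparison}

Theorem~\ref{T1} covers, for instance, constant $\nu$, $u=0$ and
\[
\beta(x)=2+\frac{x\cdot e}{\sqrt{1+|x|^2}},\qquad |e|=1 .
\]
Here the temperature has different limits in different directions, so the
state is far from any single equilibrium in regions of infinite volume.
More generally, the theorem covers every smooth profile with
$\nabla g(x)\to0$ as $|x|\to\infty$. No rate of decay is needed, and $g$ may
keep oscillating with a large amplitude. We use neither mixing nor
uniqueness of Gibbs states, and thus the values of $g$ may cross phase
boundaries. Since \eqref{temp} is stable under time shifts, the global
solutions form a one-parameter group on an invariant set, and this set has
full measure in all these states.

We now turn to earlier results. Lanford \cite{Lan68} constructed the
dynamics for $d=1$ and bounded forces. Fritz and Dobrushin \cite{FD}
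treated singular potentials of finite range for $d=2$, and infinite range
was allowed in \cite{BPY}. For $d=3$, Caglioti, Marchioro and Pulvirenti
\cite{CMP} dealt with bounded nonnegative potentials of finite range. This
was extended in \cite{CMS} to bounded superstable potentials of long range.
These two works use the fact that a bounded potential hardly deflects a
fast particle, which fails for a singular core. Singular potentials in any
dimension are covered by \cite{PPT}, but only almost surely in equilibrium.
Siegmund-Schultze \cite{SS} obtained solutions in any dimension for
translation invariant initial states, without uniqueness. To our knowledge,
Theorem~\ref{T1} is the first global existence and uniqueness result for a
singular potential in three dimensions and states of the kind just
described. Theorem~\ref{T2}(i) also appears to be new at arbitrary density.

Besides \cite{KK}, we use several known ideas. Inequalities like \eqref{KK}
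belong to the theory of superstability \cite{Ru}, and the conditional
estimate in Section~\ref{SG} is of the type used in \cite{KPR}. Bounding a
trajectory through the stationarity of a localized flow is the method of
\cite{Lan75,MPP,PPT}. We use it only to start the induction. Comparing a
rough solution with a regular one, at a rate set by the regular one alone,
is the principle of weak-strong stability \cite{Da}. The induction over
scales is in the spirit of \cite{FS}. What is new is the comparison of two
levels of removal in Lemma~\ref{Lcomp}, and the resulting
Lemma~\ref{Lstep}.

We do not obtain all times for all admissible states. For example, for two
half-spaces at different temperatures, Theorem~\ref{T2} gives a finite
time, which tends to infinity as the difference tends to zero. Conservation
of energy alone cannot remove this restriction, see the three-dimensional
example in \cite{FD}. Also, unlike in \cite{FD,CMP}, our set of initial
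data is not described by an explicit condition.

\section{The Proofs}

Both classes of states in Theorem~\ref{T2} are invariant under
$p\mapsto-p$, so we consider $t\in[0,T]$ only. Constants $C,c$ depend on $d$
and $U$ and, where a state is involved, on $\lambda$, $M$ and the bounds of
$g$. The words ``for large $E$'' refer to a threshold which may also depend
on an upper bound for $T$. We write $x_{ij}=x_i-x_j$, and $B(z,r)$ for a
closed ball.

\subsection{Elementary estimates and the proof of Lemma~\ref{Ldom}}

For $E\geq1$, put
\[
\delta=\delta(E)=\tfrac14\big(c_0/(2E)\big)^{1/s},\qquad
K(x)=(1+|x|/\delta)^{-\sigma},\qquad \omega=\sqrt E/\delta .
\]
Since $s\geq2d\geq6$, we have $1\leq\omega\leq CE^{2/3}$ and
$\delta^{-d}\leq CE^{1/2}$. By Assumption~\ref{Ass},
\begin{equation}\label{sep}
h_i\leq E\quad\Longrightarrow\quad |v_i|\leq\sqrt{2E}\ \text{ and }\
|x_{ij}|\geq4\delta\ \text{ for all }j\neq i .
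\end{equation}
As $\sigma\leq s$ and $(1+|x|)^{-\sigma}\leq\delta^{-\sigma}K(x)$, for each
fixed $\theta>0$ we also have
\begin{equation}\label{pot}
|\nabla^k\phi(x)|+|\nabla^k\psi(x)|\leq C_\theta E\delta^{-k}K(x),\qquad
|x|\geq\theta\delta,\quad k=0,1,2 .
\end{equation}
Let the points $x_i$ be $\delta$-separated, and let $w=w_{z,L}$ with
$L\geq\delta$. Then, for all $y$,
\begin{equation}\label{sum}
\sum_iK(x_i-y)\leq C,\qquad \sum_iw(x_i)K(x_i-y)\leq Cw(y),
\end{equation}
and here $\delta$ may be any positive number. The first bound holds because
$\sigma>d$. The second follows from it and from
\[
w(x)K(x-y)\leq2^\sigma w(y)\,[K(x-y)+K(x-z)] .
\]
This inequality is clear if $|x-z|\geq|y-z|/2$. Otherwise
$|x-y|\geq|y-z|/2\geq|x-z|$, and one uses that $(1+r/L)/(1+r/\delta)$ is
nonincreasing in $r$. For $\delta(E)$-separated points and $r\geq1$, we
shall also use
\begin{equation}\label{far}
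\sum_{|x_i-y|\geq r}|x_i-y|^{-\sigma}\leq CE^{1/2}r^{-\kappa}.
\end{equation}

Along a finite Newtonian motion,
\begin{equation}\label{hdot}
\dot h_i=\sum_{j\neq i}(J_{ij}+P_{ij}),\quad
J_{ij}=-\tfrac12(v_i+v_j)\cdot\nabla\phi(x_{ij})=-J_{ji},\quad
P_{ij}=-v_i\cdot\nabla\psi(x_{ij}).
\end{equation}
If all the energies are at most $E$, then \eqref{sep}--\eqref{sum} give
\begin{equation}\label{crude}
\sum_{j\neq i}(|J_{ij}|+|P_{ij}|)\leq C\omega E\leq CE^{5/3}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{Ldom}]
If $n_y\geq2$, divide $Q_y$ into $l^d$ equal cubes, where
$l=\lfloor(n_y/2)^{1/d}\rfloor$. At least $n_y/2$ particles share a cube
with another one, and each of them has $h_i\geq cl^s\geq cn_y^2$. Hence
$n_y^3\leq CH_y$, which is trivial for $n_y\leq1$. By the Cauchy-Schwarz
inequality,
\[
\sum_{x_i\in Q_y}(1+|v_i|)\leq2(n_yH_y)^{1/2}\leq CH_y^{2/3}.
\]
The left side of \eqref{dom} is therefore at most
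$C\sum_{y,y'}w(y)(1+|y-y'|)^{-\sigma}H_y^{2/3}H_{y'}^{1/3}$. Now use
$H_y^{2/3}H_{y'}^{1/3}\leq H_y+H_{y'}$, and \eqref{sum} with $\delta=1$.
\end{proof}

\subsection{Local equilibrium states}\label{SG}

Let $A$ be a set of cells in the volume of $\mu_N$, and let $G_A$ be the sum
of the terms of \eqref{G} which involve a particle in these cells. Let
$a(y)$ be proportional to $(1+|y|)^{-\sigma}$, with $\sum_ya(y)=1$. Put
$W=a*\one_A$ and $\lambda=(\inf\beta)/6$. Then $0\leq W\leq1$ and
$\sum_yW_y=|A|$. By Lemma~\ref{Ldom}, any fixed multiple of $n_y^2$ is at
most $\lambda H_y/2+C$. Thus
\begin{align*}
G_A&\geq3\lambda\sum_{z\in A}H_z-C\sum_{z\in A}n_z
-C\sum_{z\in A}\sum_ya(z-y)n_zn_y\\
&\geq2\lambda\sum_{z\in A}H_z-C|A|-F,\qquad
F:=C\sum_{y\notin A}W_yn_y^2 .
\end{align*}
Taking for $A$ the whole volume, we see that $\mu_N$ is well defined and
satisfies \eqref{R} with some least constant $M_N<\infty$. For general $A$,
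\eqref{RW} gives $\mu_N(e^F)\leq\exp[(C+M_N/2)|A|]$.

Given the particles outside the cells of $A$, those inside have density at
most $e^{-G_A}$, because the empty configuration contributes $1$ to the
normalizing factor. The Lebesgue-Poisson integral of
$\exp[-\lambda\sum_AH_z]$ over the inside particles is at most $e^{C|A|}$.
Hence the left side of \eqref{R} is at most $e^{C|A|}\mu_N(e^F)$. So
$M_N\leq C+M_N/2$, and \eqref{R} holds uniformly in $N$.

The same bounds show that the marginal density of $\mu_N$ in the cells of
$A$ is at most $\exp[C|A|-\lambda\sum_i|p_i|^2]$, which is integrable. Weak
compactness in $L^1$, a diagonal argument and Kolmogorov's extension theorem
yield a subsequence converging on all local events. Every such limit
satisfies \eqref{R}, since the $H_z$ are local and nonnegative.

\subsection{Comparison of two motions}

Fix $\gamma$ and $T$. A \emph{reference motion of level} $E$ is a finite
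family $Y$ of paths $(y_j(t),\eta_j(t))$ starting at points $(q_j,p_j)$ of
$\gamma$, each present during an initial segment of $[0,T]$. We require
that $|y_j(t)-q_j|\leq T\sqrt{2E}$ and $h_j(Y(t))\leq E$ as long as $j$ is
present. A label $i$ is \emph{$\varepsilon$-Newtonian} for $Y$ if
$h_i(\gamma)\leq E$, its path is present and Lipschitz on all of $[0,T]$,
and almost everywhere
\[
\dot y_i=\eta_i,\qquad
\Big|\dot\eta_i+\sum_{j\neq i}\nabla U(y_{ij})\Big|\leq\varepsilon ,
\]
the sum being over the particles present in $Y$. The point of the next
lemma is that the growth rate depends on $E$ and not on $E'$.

\begin{lemma}\label{Lcomp}
There is $\Theta\geq2$, depending only on $U$, such that the following
holds for large $E$. Let $E'\geq\Theta E$, $L=(E')^3$, $z\in\R^d$,
$w_i=w_{z,L}(q_i)$ and $X=X^{E',n}$. Let $Y$ be a reference motion of level
$E$, and $\mathcal N$ a set of $\varepsilon$-Newtonian labels with
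$|q_i|\leq n$. Let $\mathcal S$ consist of the other labels initially
present in $X$ or $Y$. With $h_i(X(t))=0$ for labels absent from $X(t)$,
put
\[
\Xi=e^{CTE^{2/3}}\Big[\sum_{i\in\mathcal S}w_i\big(h_i(X(0))+E\big)
+\varepsilon EL^d\Big].
\]
\begin{itemize}
\item[(a)] If $i$ is removed from $X$ during $(0,T]$, then $w_iE'\leq\Xi$.
\item[(b)] If $i\in\mathcal N$ and $\Xi<w_iE$, then $i$ is present in $X$
throughout $[0,T]$, and $|x_i-y_i|+|v_i-\eta_i|\leq\Xi/(w_i\sqrt E)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $h_i=h_i(X(t))$, and take $\delta$, $K$, $\omega$ at level $E$. For
$i\in\mathcal N$ present in $X$, set
\[
b_i=\min\Big\{1,\ \frac{|x_i-y_i|}{\delta}+\frac{|v_i-\eta_i|}{\sqrt E}
+\Big(\frac{h_i}E-\Theta+1\Big)_+\Big\}.
\]
Set $b_i=1$ for all other labels of $\mathcal N\cup\mathcal S$. At a given
time, call $i$ \emph{tame} if $b_i<1$, and \emph{wild} otherwise. Tame
particles are $2\delta$-separated in $X$ and have $|v_i|\leq3\sqrt E$. By
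\eqref{pot} and \eqref{sum}, there is $C_1$, independent of $\Theta$, such
that for tame $i$
\begin{equation}\label{C1}
1+\frac12|v_i|^2+\frac12\sum_{j\neq i,\ j\text{ tame}}\phi(x_{ij})\leq C_1E .
\end{equation}
Fix $\Theta=C_1+2$. A tame $i$ has $h_i<\Theta E$. So \eqref{pot} applies to
$x_{ij}$ for every $j\neq i$ present in $X$, and to $y_{ij}$ for every
$j\neq i$ present in $Y$. Define
\[
m_i=b_i(h_i+E),\qquad\Phi=\sum_iw_im_i,\qquad
\Sigma_i=\sum_{j\text{ in }X}K(x_{ij})m_j+\sum_{j\text{ in }Y}K(y_{ij})m_j .
\]
The last quantity is used for tame $i$ only, and its sums include $j=i$. No
particle moves farther than $L$, so $w_j$ is comparable with $w_{z,L}(x_j)$
and with $w_{z,L}(y_j)$. Summing first over $i$ and using \eqref{sum}, we
get
\begin{equation}\label{Sig}
\sum_{i\text{ tame}}w_i\Sigma_i\leq C\Phi .
\end{equation}
Furthermore, for tame $i$ and any $j\neq i$ in $X$,
\begin{equation}\label{JP}
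|J_{ij}|+|P_{ij}|+|P_{ji}|\leq C\omega K(x_{ij})(h_j+E),\qquad
\sum_{j\text{ in }X}K(x_{ij})(h_j+E)\leq CE+\Sigma_i .
\end{equation}
The first bound uses \eqref{pot} and $\sqrt E(|v_i|+|v_j|)\leq C(h_j+E)$. In
the second, the tame $j$ contribute at most $CE$, and the wild $j$ have
$h_j+E=m_j$.

Between the removal times of $X$, the functions $b_i$ and $h_i$ are
Lipschitz. We estimate the two parts of $\dot\Phi$ at almost every time.

\emph{The change of $b_i$.} For wild $i$ we have $\dot b_i=0$ almost
everywhere. Let $i$ be tame. The first of the three summands defining $b_i$
has derivative at most $\omega b_i\leq\omega\Sigma_i/E$. For the second,
note that a tame $j$ has $|y_{ij}|\geq4\delta$ and
$|x_{ij}-y_{ij}|\leq\delta(b_i+b_j)$. By \eqref{pot},
\[
|\nabla U(x_{ij})-\nabla U(y_{ij})|\leq CE\delta^{-1}K(y_{ij})(b_i+b_j).
\]
For wild $j$ we bound its forces in $X$ and in $Y$ separately by
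\eqref{pot}. Since $Eb_j\leq m_j$, this gives
$|\dot v_i-\dot\eta_i|\leq C\delta^{-1}\Sigma_i+\varepsilon$.

The third summand can change only when $h_i\geq(\Theta-1)E$. By \eqref{C1},
the wild particles then contribute at least $E$ to $h_i$, so that
\[
E\leq\frac12\sum_{j\text{ wild, in }X}\phi(x_{ij})\leq C\Sigma_i .
\]
In this case \eqref{hdot} and \eqref{JP} give
$|\dot h_i|\leq C\omega\Sigma_i$. Altogether,
$E\dot b_i\leq C\omega\Sigma_i+\varepsilon\sqrt E$. As
$\sum_{i\text{ tame}}w_i\leq CE^{1/2}L^d$, we obtain from \eqref{Sig}
\begin{equation}\label{part1}
\sum_iw_i\dot b_i(h_i+E)\leq C\omega\Phi+C\varepsilon EL^d .
\end{equation}

\emph{The change of $h_i$.} By \eqref{hdot}, a pair $\{i,j\}$ in $X$
contributes to $\sum_iw_ib_i\dot h_i$ the amount
\[
(w_ib_i-w_jb_j)J_{ij}+w_ib_iP_{ij}+w_jb_jP_{ji}.
\]
If $i$ is tame, this is at most $C\omega K(x_{ij})(w_ib_i+w_jb_j)(h_j+E)$.
By \eqref{JP}, the terms with $w_ib_i$ sum over $j$ to at most
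$C\omega w_i\Sigma_i$. By \eqref{sum}, those with $w_jb_j$ sum over tame $i$
to at most $C\omega w_jm_j$. So the pairs containing a tame particle
contribute at most $C\omega\Phi$.

Now let $i$ and $j$ both be wild, so that $b_i=b_j=1$. If $J_{ij}\neq0$,
then $|q_i-q_j|\leq1+2T\sqrt{2E'}\leq E'$, whence
$|w_i-w_j|\leq Cw_iE'/L$. By \eqref{crude} at level $E'$, the terms with
$J_{ij}$ add up to at most
\[
C(E')^{8/3}L^{-1}\sum_{i\text{ wild}}w_i\leq C\Phi .
\]
The terms with $P_{ij}$ and $P_{ji}$ add up to at most $C\Phi$ by
\eqref{dom}, applied to the wild particles of $X$.

Together with \eqref{part1}, this proves
$\dot\Phi\leq C\omega\Phi+C\varepsilon EL^d$. A particle being removed from
$X$ has $h_i=E'\geq\Theta E$, and hence already $b_i=1$. Therefore no $b_j$
or $h_j$ increases at a removal. The disappearance of a particle from $Y$
does not change $\Phi$, since its label is in $\mathcal S$. Finally,
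$b_i(0)=0$ on $\mathcal N$. Gronwall's inequality gives $\Phi\leq\Xi$ on
$[0,T]$. Claim (a) follows by taking the left limit at the removal time.
Claim (b) follows from $b_i\leq\Phi/(w_iE)<1$.
\end{proof}

\begin{corollary}\label{Cloc}
For large $E$ the following holds. Let $\rho\geq\exp(E^{0.7})$, $z\in\R^d$
and $n\geq|z|+\rho$. Let $Y$ be a reference motion of level $E$ for which
all labels with $q_j\in B(z,\rho)$ are $\rho^{-\kappa/2}$-Newtonian. Then
each particle with $|q_i-z|\leq\sqrt d$ is present in $X^{\Theta E,n}$
throughout $[0,T]$, and
\[
|x_i-y_i|+|v_i-\eta_i|\leq\rho^{-\kappa/3}.
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{Lcomp} with $E'=\Theta E$ and
$\mathcal N=\{j:q_j\in B(z,\rho)\}$. In each of the two motions the initial
positions are $\delta(E')$-separated. So \eqref{far} gives
\[
\Xi\leq e^{CTE^{2/3}}\big[CE^{3/2}L^\sigma\rho^{-\kappa}
+EL^d\rho^{-\kappa/2}\big]\leq\rho^{-\kappa/3}.
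\]
Since $w_i\geq1/2$, claim (b) applies.
\end{proof}

\subsection{Proof of Lemma~\ref{Lstep}}

Let $E'=\exp(E^{0.8})$, $L=(E')^3$ and $R=R(E)$. We first show that, for
large $E$, every $z\in\B_{E'}$ satisfies
\begin{equation}\label{many}
\sum_yw_{z,L}(y)\big[\one_{\B_E}(y)+H_y\one_{\{H_y\geq E\}}\big]
\geq(E')^{0.98},
\end{equation}
where $H_y=H_y(\gamma)$. This is clear if $H_z\geq E'$. Otherwise some
particle from $Q_z$ is removed from $X^{E',n}$ during $(0,T]$ for infinitely
many $n$. For these $n$, apply Lemma~\ref{Lcomp}(a) with $Y=X^{E,n}$ and
$\varepsilon=0$, taking for $\mathcal N$ the labels present in $Y(T)$. This
yields
\[
E'/2\leq e^{CTE^{2/3}}\sum_{i\in\mathcal S_n}w_i\big(h_i(\gamma)+E\big),
\]
where the labels in $\mathcal S_n$ have $h_i(\gamma)<E'$ and are absent from
$X^{E,n}(T)$. The series over all labels with $h_i(\gamma)<E'$ converges by
\eqref{sep}. So we may take the upper limit in $n$ under the sum, after
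which only particles from cells of $\B_E$ remain. In such a cell $Q_y$, the
particles with $h_i(\gamma)<E$ have total $h_i(\gamma)+E$ at most
$CE^{3/2}$. For the others this total is at most
$2H_y\one_{\{H_y\geq E\}}$. This proves \eqref{many}.

Let $A\neq\emptyset$ be a finite subset of a coset of $R(E')\Z^d$, and put
$W=\sum_{z\in A}w_{z,L}$. Since $R(E')\geq L$, \eqref{sum} gives $W\leq C_2$
for a constant $C_2$. Also $\sum_yW_y\leq CL^d|A|$. By \eqref{many}, on the
event $A\subset\B_{E'}$ one of the sums
\[
S_1=\sum_yW_y\one_{\B_E}(y),\qquad S_2=\sum_yW_yH_y\one_{\{H_y\geq E\}}
\]
is at least $|A|(E')^{0.98}/2$.

For a coset $\Pi$ of $R\Z^d$, expand the product below and use \eqref{P}:
\[
\mu\Big(\prod_{y\in\Pi}\big[1+(e^{W_y}-1)\one_{\B_E}(y)\big]\Big)\leq
D\exp\big[Ce^{-E^{0.9}}L^d|A|\big]\leq De^{|A|}.
\]
Jensen's inequality over the $R^d$ cosets then gives
$\mu(\exp[R^{-d}S_1])\leq De^{|A|}$. Next, with $c=\lambda/(2C_2)$,
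convexity gives
\[
\big(e^{cW_yH_y}-1\big)\one_{\{H_y\geq E\}}\leq
C_2^{-1}W_y\,e^{-\lambda E/2}e^{\lambda H_y}.
\]
Expanding in the same way and using \eqref{R}, we find
\[
\mu(e^{cS_2})\leq\exp\big[Ce^{-\lambda E/2}L^d|A|\big]\leq e^{|A|}.
\]
For large $E$ we have $R^d\leq(E')^{0.01}$, so Chebyshev's inequality yields
\[
\mu(A\subset\B_{E'})\leq2D\exp\big[-(E')^{0.95}|A|\big]\leq
D\exp\big[-(E')^{0.9}|A|\big].
\]
None of the conditions imposed on $E$ involves $D$. \qed

\subsection{The start of the induction}

\begin{lemma}\label{Lall}
With a suitable choice of $T_0$ and $\epsilon_T$, in both cases of
Theorem~\ref{T2} all large levels are sub-Poissonian with a common constant
$D$.
\end{lemma}

\begin{proof}
Take $E_*$ large enough for Lemma~\ref{Lstep} and for the estimates below,
and put $E^*=\exp(E_*^{0.8})$. The iterates of $[E_*,E^*]$ under
$E\mapsto\exp(E^{0.8})$ cover $[E_*,\infty)$. It is thus enough to prove
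\eqref{P} for $E\in[E_*,E^*]$ with a common $D$.

\emph{Case (i).} Choose $E_*$ for $T\leq1$, and then put
$T_0=c(E^*)^{-2/3}\leq1$ with $c$ small. By \eqref{crude}, a particle of
$X^{E,n}$ with $h_i(\gamma)<E/2$ is not removed up to time $T_0$. Hence
$z\in\B_E$ implies $H_z\geq E/2$. Now \eqref{R} gives \eqref{P} with $D=1$.

\emph{Case (ii).} Put $\epsilon_T=R(E^*)^{-d-2}$. For $E\in[E_*,E^*]$, let
$R=R(E)$, $\rho=\exp(E^{0.7})$ and $B_z=B(z,R/3)$. Since
${\rm osc}(g)<\epsilon_T$, there is a finite set $A_0\subset\Z^d$,
independent of $E$, such that
\begin{equation}\label{flat}
\sup_{x\in B_z}|g(x)-g(z)|\leq R^{-d-1},\qquad z\notin A_0 .
\end{equation}
We prove \eqref{P} with $D=1$ for sets $A$ disjoint from $A_0$. It then
holds for all $A$ with $D=\exp(E^*|A_0|)$.

Fix a smooth $\chi:\R^d\to[0,1]$ which equals $1$ on $B(0,2)$ and vanishes
outside $B(0,3)$. Put $\chi_z(x)=\chi((x-z)/\rho)$. Let $S^z_t$ be the flow
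of the particles in $B_z$ defined by
\begin{equation}\label{flow}
\dot x_i=\chi_z(x_i)(v_i-u(z)),\qquad
\dot v_i=-\chi_z(x_i)\sum_{j\neq i,\ x_j\in B_z}\nabla U(x_{ij})
+\frac{\nabla\chi_z(x_i)}{\beta(z)} .
\end{equation}
Particles with $\chi_z(x_i)=0$ keep their positions and velocities. The
others, which we call \emph{mobile}, stay in $\{\chi_z>0\}$. Let $G^z$ be
the expression \eqref{G} for the particles in $B_z$, with $g$ replaced by
the constant $g(z)$. Along \eqref{flow},
\[
\frac d{dt}G^z=\sum_i(v_i-u(z))\cdot\nabla\chi_z(x_i).
\]
As $U$ is bounded below, Gronwall's inequality keeps $G^z$ bounded on
bounded time intervals, and so the flow is global. The right side is also
the divergence of the vector field in \eqref{flow}. Therefore $S^z_t$
preserves $e^{-G^z}$ times the Lebesgue-Poisson measure.

Call $z$ \emph{calm} if all energies, computed within $B_z$, stay at most
$E/\Theta$ along this flow for $t\in[0,T]$. This is a local event. If $z$ is
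calm, the paths $(x_i(t)+tu(z),v_i(t))$ form a reference motion of level
$E/\Theta$. Particles starting in $B(z,\rho)$ remain, under \eqref{flow}, in
$B(z,2\rho)$, so their labels are $0$-Newtonian. By Corollary~\ref{Cloc},
$z\notin\B_E$. It remains to bound the probability that no $z\in A$ is calm.
By locality, we may do this for $\mu_N$ with $N$ large.

While all energies are at most $E$, we have $|\dot h_i|\leq CE^{5/3}$ along
\eqref{flow} as well, by \eqref{sep}--\eqref{sum}. So if $z$ is not calm,
there are a time $t_z\in E^{-1}\Z\cap[0,T]$ and a cell $Q_{y_z}$ meeting
$B_z$ which at that time contains a particle of energy at least
$E/(2\Theta)$. There are at most $[C(1+TE)R^d]^{|A|}$ choices of
$(t_z,y_z)_{z\in A}$. Fix one of them. The balls $B_z$, $z\in A$, are
disjoint, so the flows commute, and the cells $Q_{y_z}$ are distinct. Put
\[
S=\prod_{z\in A}S^z_{t_z},\qquad
\mathcal F=\{H_{y_z}\geq E/(2\Theta)\text{ for all }z\in A\}.
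\]
We have to estimate $\mu_N(S^{-1}\mathcal F)$. By \eqref{R},
$\mu_N(\mathcal F)\leq e^{-cE|A|}$.

Let $\Delta$ be the sum of those terms of $G-\sum_{z\in A}G^z$ which involve
a mobile particle. The other terms are unchanged by $S$, and hence the
measure $e^\Delta\mu_N$ is $S$-invariant. The terms of $\Delta$ are of two
kinds.
\begin{itemize}
\item Those involving only particles of one ball $B_z$. By \eqref{flat} and
\eqref{dom}, their absolute values add up to at most
$CR^{-d-1}\sum H_y$, the sum being over the cells which meet $B_z$.
\item Tail interactions between a mobile particle of $B_z$ and a particle
outside $B_z$. Their cells satisfy $|y-y'|\geq R/4$, and such a pair of
cells contributes at most
$C|y-y'|^{-\sigma}n_yn_{y'}\leq C|y-y'|^{-\sigma}(H_y+H_{y'})$.
\end{itemize}
Thus $|\Delta|\leq\sum_yW_yH_y$, with nonrandom weights which for large $E$
satisfy
\[
0\leq W_y\leq CR^{-\kappa}\leq\lambda/2,\qquad
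\sum_yW_y\leq C|A|\big(R^{-1}+\rho^dR^{-\kappa}\big)\leq|A| .
\]
By \eqref{RW}, $\mu_N(e^{2|\Delta|})\leq e^{C|A|}$. The Cauchy-Schwarz
inequality, used twice, and the invariance of $e^\Delta\mu_N$ give
\[
\mu_N(S^{-1}\mathcal F)\leq
\mu_N(e^\Delta\one_{\mathcal F})^{1/2}\mu_N(e^{-\Delta})^{1/2}\leq
\mu_N(\mathcal F)^{1/4}\mu_N(e^{2|\Delta|})^{1/2}.
\]
Summing over the choices of $(t_z,y_z)$, we arrive at
\[
\mu(A\subset\B_E)\leq\big[C(1+TE)R^de^{-cE}\big]^{|A|}\leq
\exp(-E^{0.9}|A|).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

Put $E_k=\Theta^k$ and $\rho_k=\exp(E_k^{5/6})$. Fix $z\in\Z^d$ and a large
$k_0$. Let $\Omega_{k_0}$ be the event that, for every $k\geq k_0$, no cell
of $\B_{E_k}$ meets $B(z,2\rho_k)$. By Lemma~\ref{Lall},
\begin{equation}\label{Om}
1-\mu(\Omega_{k_0})\leq CD\sum_{k\geq k_0}\rho_k^d\exp(-E_k^{0.9})\leq
CD\exp(-E_{k_0}^{0.9}/2).
\end{equation}

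Let $\gamma\in\Omega_{k_0}$ and $I_k=\{i:q_i\in B(z,\rho_k)\}$. For
$k\geq k_0$, choose $n_k\geq|z|+2\rho_k$ so large that all particles
starting in $B(z,2\rho_k)$ are present at time $T$ in $X^k:=X^{E_k,n_k}$.
For $i\in I_k$, apply Corollary~\ref{Cloc} with $Y=X^k$, center $q_i$ and
radius $\rho_k$. It gives
\[
\sup_{t\leq T}\big(|x_i^{k+1}-x_i^k|+|v_i^{k+1}-v_i^k|\big)\leq
\rho_k^{-\kappa/3}.
\]
For large $k$ we have $\sum_{l\geq k}\rho_l^{-\kappa/3}\leq\delta(E_k)$.
Thus each path converges uniformly as $k\to\infty$, and we denote the limit
by $X$. Moreover, in $X$ and in every $X^m$ with $m\geq k$, the particles of
$I_k$ are $2\delta(E_k)$-separated and have speeds at most $2\sqrt{E_k}$.

In particular, for $k_0\leq l<m$ the particles of $I_{l+1}\setminus I_l$
stay outside $B(z,3\rho_l/4)$, both in $X^m$ and in $X$. The particles of
$X^m$ not in $I_m$ stay outside $B(z,3\rho_m/4)$ and are
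$\delta(E_m)$-separated. Let $k\geq k_0$ and $q_i\in B(z,\rho_k/4)$, so that
particle $i$ stays in $B(z,\rho_k/2)$. By \eqref{far}, the total force
exerted on it by the particles outside $I_k$ is at most
\[
C\sum_{l\geq k}E_{l+1}^{1/2}\rho_l^{-\kappa},
\]
uniformly in $m\geq k$. This tends to zero as $k\to\infty$. So we can pass
to the limit in the integrated equations, and $X$ solves \eqref{N}.

For the same $i$, only particles of $I_k$ come within the range of $\phi$.
Hence $h_i(X(t))\leq CE_k$ by \eqref{pot} and \eqref{sum}. Since
$E_k=\log^{6/5}\rho_k$ and $E_{k+1}=\Theta E_k$, the solution is tempered.
By \eqref{Om}, the union of the events $\Omega_{k_0}$ has full measure.
Finally, on $\Omega_{k_0}$ the particles from $Q_z$ have energies at most
$CE_{k_0}$. By the uniqueness proved next, $X$ does not depend on $z$ or
$k_0$, and so \eqref{tail} follows from \eqref{Om}. \qed

\subsection{Proof of Theorem~\ref{T1}}

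Let $Z$ be a tempered solution on $[0,T]$ starting at $\gamma$. Put
$\rho=\exp(E^{0.8})$, where $E$ is large depending on $Z$. Let $Y$ be the
restriction of $Z$ to the labels with $|q_j|\leq3\rho$. By \eqref{temp},
their energies are $O(E^{0.96})$, so $Y$ is a reference motion of level $E$.

Split the omitted particles into dyadic shells according to their initial
positions. By \eqref{temp}, \eqref{sep} and \eqref{far}, the force they
exert on a particle with $|q_j|\leq2\rho$ is
\[
O\Big(\sum_{l\geq0}(2^l\rho)^{-\kappa}\log^{3/5}(2^l\rho)\Big),
\]
which is at most $\rho^{-\kappa/2}$ for large $E$. For $|q_i|\leq\rho$,
Corollary~\ref{Cloc} with center $q_i$ now shows that the $i$th path of $Z$
is within $\rho^{-\kappa/3}$ of the $i$th path of
$X^{\Theta E,\lceil2\rho\rceil}$. The latter depends only on $\gamma$ and
$E$. Letting $E\to\infty$ proves uniqueness.

If ${\rm osc}(g)=0$, then Theorem~\ref{T2}(ii) applies for every integer
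$T$. By uniqueness, the resulting solutions extend one another, and together
they give the global solution. \qed

\end{document}
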